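\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Flt}{Flt}

\title[Dilations of lattice polytopes with given degree]
{Unimodular triangulations of dilated lattice polytopes with given degree}
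\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The degree of a lattice polytope is the degree of its $h^*$-polynomial. We prove that for every $d$ there is a positive integer $c$ such that the $c$-th dilation of any lattice polytope of degree at most $d$, in any dimension, has a unimodular triangulation. This is a dimension-free form of the theorem of Knudsen, Mumford and Waterman. It follows from Nill's theorem on simplices of fixed degree and a new extension theorem: a rational triangulation can be made smooth, with controlled denominators, without touching the simplices that are already smooth. As an application, a Gorenstein toric singularity has a resolution, isomorphic over the smooth locus, whose discrepancies are bounded in terms of the difference between the dimension and the minimal log discrepancy.
\end{abstract}

\maketitle

\section{Introduction and main results}

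Let $P\subseteq\R^n$ be a lattice polytope with respect to $\Z^n$. Its $h^*$-polynomial is defined by
\[\sum_{k\ge0}|kP\cap\Z^n|\,t^k=\frac{h^*_P(t)}{(1-t)^{\dim(P)+1}},\]
and the degree of $h^*_P$ is called the \emph{degree} $\deg(P)$ of $P$. It is at most $\dim(P)$. By Stanley's monotonicity theorem \cite{Sta93}, lattice polytopes $Q\subseteq P$ satisfy $\deg(Q)\le\deg(P)$.

Batyrev and Nill \cite{BN07} proposed to view the degree as a substitute for the dimension. The finiteness theorems and volume bounds of \cite{Bat07,Nil08,HNP09} support this view. The result we need from this circle of ideas concerns simplices.

\begin{definition}
For a rational point $p\in\R^n$ let $\den(p)$ be its denominator, and put $\hat p:=\den(p)\,(p,1)\in\Z^{n+1}$. For a rational simplex $\sigma$ let $\Lambda_\sigma$ be the set of lattice points in the linear span of the vectors $\hat p$, where $p$ runs over the vertices. We call $\sigma$ \emph{smooth} if these vectors form a basis of $\Lambda_\sigma$. A smooth lattice simplex is called \emph{unimodular}.

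The \emph{support} $\supp(\sigma)$ of a lattice simplex is the set of vertices $p$ such that $\hat p$ has a non-integral coefficient in some element of $\Lambda_\sigma$.
\end{definition}

Thus a vertex lies outside the support exactly when $\sigma$ is a lattice pyramid with this apex. The following is proved in \cite[Section 2]{Nil08}.

\begin{thm}[Nill]\label{nill}
Let $d\ge1$. A lattice simplex $\sigma$ of degree at most $d$ satisfies $|\supp(\sigma)|\le4d-1$.
\end{thm}

We apply this to the problem behind semistable reduction \cite[Chapter III]{KKMS73}.

\begin{thm}[Knudsen, Mumford, Waterman]\label{kmw}
For every lattice polytope $P$ there is a positive integer $c$ such that $cP$ has a triangulation into unimodular simplices.
\end{thm}

Haase, Paffenholz, Piechnik and Santos \cite{HPPS21} bounded $c$ in terms of the dimension and the volume. Liu \cite{Liu21} showed that all $c$ beyond a threshold depending on $P$ work. In dimension three one can take $c=4$, by Kantor and Sarkaria \cite{KS03}; see also \cite{SZ13}. For unimodular covers, Bruns and Gubeladze \cite{BG02} gave a bound in terms of the dimension. Whether such a bound exists for triangulations is asked in \cite{SZ13,Liu21}.

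\medskip

Our main result is that neither the volume nor the dimension is needed. The degree suffices.

\begin{thm}\label{main}
For every $d\ge1$ there is a positive integer $c(d)$ with the following property. If $P$ is a lattice polytope of any dimension with $\deg(P)\le d$, then $c(d)P$ has a unimodular triangulation.
\end{thm}

The triangulation can be chosen to refine the dilation of any given lattice triangulation of $P$. We do not claim that it is regular, and we make no attempt to estimate $c(d)$ from above.

\begin{example}
Let $P$ be a simplex with $2d$ vertices such that $\Lambda_P$ is generated by the vectors $\hat p$ and half their sum. Then $h^*_P(t)=1+t^d$. For $k<d$ the lattice points of $kP$ lie in a coset of a sublattice of index two. Hence $c(d)\ge d$; compare \cite{SZ13}.
\end{example}

The \emph{Cayley sum} of lattice polytopes $P_1,\dots,P_m\subseteq\R^q$ is the convex hull of the polytopes $P_i\times\{e_i\}\subseteq\R^q\times\R^m$. Its degree is at most $q$ by \cite{BN07}.

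\begin{cor}
The $c(q)$-th dilation of a Cayley sum of any number of lattice polytopes in $\R^q$ has a unimodular triangulation.
\end{cor}

\begin{example}
Take $m\ge2$ primitive segments in $\R^2$ whose pairwise determinants have absolute value at least $2$. Their Cayley sum has degree $2$ and dimension $m+1$. Any two of the segments span a face which is an empty, non-unimodular tetrahedron. So the Cayley sum has no unimodular triangulation and is not a lattice pyramid. In particular, removing lattice pyramids does not reduce Theorem \ref{main} to bounded dimension, even for $d=2$.
\end{example}

By Theorem \ref{nill}, each simplex in a lattice triangulation of $P$ is an iterated pyramid over a face of bounded dimension. We would like to subdivide only these faces. The obstacle is that a pyramid direction of one simplex may belong to the support of a neighbor. We therefore need subdivisions that leave given simplices untouched. In what follows, a \emph{complex} is a finite geometric simplicial complex with rational vertices.

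\begin{thm}\label{ext}
Let $\cK$ be a complex in $\R^n$ whose vertices have denominators at most $N$. Then $\cK$ has a smooth refinement which contains every smooth simplex of $\cK$, and whose denominators are bounded by a function of $n$ and $N$.
\end{thm}

In particular, a smooth triangulation of the boundary of a simplex extends to the interior with controlled denominators. This allows us to remove the dimension.

\begin{thm}\label{res}
For every $s\ge1$ there is an integer $H(s)$ with the following property. Let $\cK$ be a complex of lattice simplices, of any dimension, with $|\supp(\sigma)|\le s$ for all $\sigma\in\cK$. Then $\cK$ has a smooth refinement $\cT$ such that
\begin{enumerate}
\item all denominators in $\cT$ are at most $H(s)$;
\item each simplex of $\cT$ has at most $s$ vertices that are not vertices of $\cK$;
\item $\cT$ contains every unimodular simplex of $\cK$.
\end{enumerate}
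\end{thm}

Let $X_P$ be the affine Gorenstein toric variety of the cone over $P$. Its minimal log discrepancy at the fixed point is the least $k\ge1$ such that $kP$ has a relative interior lattice point. This number equals $\dim(X_P)-\deg(P)$.

\begin{cor}\label{toric}
If the minimal log discrepancy of $X_P$ at the fixed point is at least $\dim(X_P)-d$, where $d\ge 1$, then $X_P$ has a toric resolution which is an isomorphism over the smooth locus and whose exceptional divisors have log discrepancy at most $H(4d-1)$.
\end{cor}

For comparison, the bounds of Bruns and von Thaden \cite{BT17} on the generators of a toric resolution involve the dimension and the multiplicity. In view of \cite{Liu21} we expect the following, which we do not prove.

\begin{conjecture}
There is a function $k_0$ such that $kP$ has a unimodular triangulation for every lattice polytope $P$ and every $k\ge k_0(\deg(P))$.
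\end{conjecture}

\medskip

The paper is organized as follows. Theorem \ref{ext} is proved by induction on the number of directions in which a simplex has large lattice width. In the second section we construct subdivisions that lower this number. In the third section we show that this can be done without subdividing the boundary of a simplex. The fourth section contains the proof of Theorem \ref{ext}, and the fifth section the proofs of the remaining results.

\section{Thin subdivisions}

For a polytope $X$ let $L(X)$ be the linear space parallel to $\aff(X)$, and let $X^\xi$ be the face on which a linear form $\xi$ is maximal. The \emph{width} of a linear form on a compact set is its maximum minus its minimum. We write $X*Y$ for the join of polytopes in skew affine subspaces, and we allow the empty simplex in joins and links. In proofs, \emph{bounded} means bounded by a function of the numerical parameters in the hypotheses.

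Throughout this section, $W\subseteq\R^n$ is a non-zero rational subspace.

\begin{definition}
We say that $W$ is \emph{$K$-defined} over a compact set $X$ if $W$ is the common kernel of a (possibly empty) set of integral linear forms of width at most $K$ on $X$.

A polytope $Z$ is \emph{$K$-thin} with respect to $W$ if there is a real linear form of width at most $K$ on $Z$ whose restriction to $W$ is non-zero and takes integer values on $W\cap\Z^n$.
\end{definition}

Thinness passes to subpolytopes. We will use three more properties.
\begin{itemize}
\item[(T1)] A rational polytope $Z$ with $W\not\subseteq L(Z)$ is $0$-thin.
\item[(T2)] If $\kappa*\lambda$ is a simplex, $W\subseteq L(\kappa)$, and $Z\subseteq\kappa$ is $K$-thin, then $Z*\lambda$ is $K$-thin.
\item[(T3)] Let $Z_0,\dots,Z_r$ lie in translates of $W$ whose images in $\R^n/W$ are affinely independent. If one non-zero integral form on $W$ has width at most $K$ on each $Z_i$, then $\conv(Z_0,\dots,Z_r)$ is $K$-thin.
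\end{itemize}
For (T1), take an integral form vanishing on $L(Z)$ but not on $W$. For (T2), add an affine function vanishing on $\kappa$ to adjust the values at the vertices of $\lambda$. For (T3), extend the form to $\R^n$ so that it has the same minimum on all $Z_i$.

If $\sigma$ is a simplex with $W\subseteq L(\sigma)$, there is a unique smallest face $\kappa$ with $W\subseteq L(\kappa)$. It is spanned by the vertices whose barycentric coordinates are not constant along $W$. We call it the \emph{carrier} of $W$ in $\sigma$.

\medskip

Our first lemma cuts a varying product of simplices into pieces, each of which has a fixed factor that collapses whenever the product degenerates. For two segments this is the idea of Kantor and Sarkaria \cite{KS03} to place two crossing lattice paths in different squares of a $2\times2$ grid. On the simplex $\Delta:=\{y\in\R_{\ge0}^{k+1}:y_0+\dots+y_k=1\}$ define
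\[m_0:=y_0,\qquad m_r:=\tfrac12\min(m_{r-1},y_r)\quad(1\le r\le k).\]

\begin{lemma}\label{tiles}
Let $F_0,\dots,F_k$ be simplices of positive dimension such that $W=L(F_0)\oplus\dots\oplus L(F_k)$. There is a finite list of Minkowski sums
\[R(y)=t_0(y)G_0+\dots+t_J(y)G_J\qquad(y\in\Delta)\]
with the following properties.
\begin{enumerate}
\item Each $G_j$ is a face of some $F_i$, and $W=\bigoplus_jL(G_j)$.
\item Each $t_j$ is an integral combination of the functions $y_i$ and $m_i$, and is positive on $\relint(\Delta)$.
\item $t_0=m_k$ and $\dim(G_0)\ge1$.
\item For $y\in\relint(\Delta)$ the polytopes $R(y)$ in the list tile $\sum_iy_iF_i$, that is, they cover it and have disjoint relative interiors.
\end{enumerate}
After numbering the vertices, the list depends only on the dimensions of the $F_i$.
\end{lemma}

\begin{proof}
Let $G$ be a simplex with vertices numbered from $0$. Write $G_{\le i}$ and $G_{\ge i}$ for the faces spanned by the vertices with numbers $\le i$ and $\ge i$. For $0<a'<a$ the polytopes $a'G_{\le i}+(a-a')G_{\ge i}$ tile $aG$. Indeed, in barycentric coordinates with sum $a$, the $i$-th one is given by
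\[x_0+\dots+x_{i-1}\le a'\le x_0+\dots+x_i.\]
Moreover, $L(G)=L(G_{\le i})\oplus L(G_{\ge i})$.

Now let $G,F$ be simplices of positive dimension with $L(G)\cap L(F)=0$. Let $a,b>0$ and $m:=\frac12\min(a,b)$. For $0\le i\le\dim(G)$ and $0\le j\le\dim(F)$ put
\[R_{ij}:=a_jG_{\le i}+(a-a_j)G_{\ge i}+b_iF_{\le j}+(b-b_i)F_{\ge j},\]
where
\[a_0:=a-m,\quad a_j:=m\ \ (j>0),\qquad b_0:=m,\quad b_i:=b-m\ \ (i>0).\]
If $a\ge b$, then $b_i=m$ for all $i$. So we obtain the $R_{ij}$ by tiling $bF$ once and then tiling $aG$ separately over each tile of $bF$. If $a\le b$, then $a_j=m$ for all $j$, and the roles are exchanged. In both cases the $R_{ij}$ tile $aG+bF$.

Each $R_{ij}$ has a summand of positive dimension with coefficient $m$. This summand is $mG$ if $i=j=0$, it is $mG_{\le i}$ if $i,j>0$, it is $mF_{\le j}$ if $i=0<j$, and it is $mF$ if $j=0<i$.

The lemma follows by induction on the number of factors, starting with $y_0F_0$. Given a tile of $y_0F_0+\dots+y_{r-1}F_{r-1}$ with distinguished summand $m_{r-1}G$, apply the construction to $m_{r-1}G+y_rF_r$ and keep the other summands. Here $m=m_r$.
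\end{proof}

The second lemma rests on Khinchine's flatness theorem, see \cite{KL88}. It states that there is a constant $\Flt(q)$ such that every $q$-dimensional convex body in $\R^q$ without interior lattice points has width at most $\Flt(q)$ with respect to some non-zero integral form.

\begin{lemma}\label{cap}
Let $R=R_0+R_1\subseteq\R^q$ be a $q$-dimensional lattice polytope, where $R_0,R_1$ are rational polytopes and $\dim(R_1)<q$. There is a function $\omega:R\cap\Z^q\to\R$, vanishing on $\partial R$, with the following property. For every linear form $\xi$ there is a non-zero integral form of width at most $2\Flt(q)$ both on $R_1^\xi$ and on the set of points where $\xi-\omega$ is maximal.
\end{lemma}

\begin{proof}
Put $R':=R_0+\frac12R_1$. Choose a continuous convex function $\psi$ on $R'$ which vanishes on the boundary and is strictly convex in the interior. For instance, if $f_1,\dots,f_p\ge0$ are the facet inequalities, take $\psi=-(f_1\cdots f_p)^{1/(2p)}$. For $x\in R$ let
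\[\phi(x):=\min\{\psi(x'):x'\in R',\ x-x'\in\tfrac12R_1\}.\]
This function is convex and vanishes on $\partial R$. Let $\omega$ be its restriction to the lattice points.

Fix $\xi$, and let $E\subseteq R'$ be the set where $\xi-\psi$ is maximal. Then $\xi-\phi$ is maximal exactly on $E+\frac12R_1^\xi$. Let $\mu$ be the maximum of $\xi-\omega$, and put
\[S:=\{x\in R:\xi(x)-\phi(x)\ge\mu\}.\]
This compact convex set contains the maximizers of $\xi-\omega$ and a translate of $\frac12R_1^\xi$. So it suffices to find a non-zero integral form of width at most $\Flt(q)$ on $S$.

Suppose that $\mu$ is smaller than the maximum of the concave function $\xi-\phi$. Then $S$ is $q$-dimensional and $\xi-\phi>\mu$ on its interior. Hence $S$ has no interior lattice points, and the flatness theorem applies.

Otherwise $S=E+\frac12R_1^\xi$. If $E$ is a point, then $S$ lies in a translate of $L(R_1)$. If not, strict convexity gives $E\subseteq\partial R'$. Since $\psi$ is zero on $\partial R'$ and negative inside, this forces $\xi\ne0$ and $E\subseteq(R')^\xi$. Then $S$ lies in the proper face $R^\xi$. In both cases some non-zero integral form is constant on $S$.
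\end{proof}

Recall that weights $\omega$ on a finite point configuration define a \emph{regular subdivision} of its convex hull. The cells are the convex hulls of the sets $\{p:a(p)=\omega(p)\}$, where $a$ is an affine function with $a\le\omega$. On a face it induces the regular subdivision given by the points in that face.

A polytope is called \emph{$N$-standard} for a complex $\cM$ if it lies in a simplex of $\cM$ and the barycentric coordinates of its vertices lie in $\frac1N\Z$.

\begin{prop}\label{blocks}
Let $\cM$ be a complex in $\R^n$ with denominators at most $N$, and let $W$ be $K$-defined over $|\cM|$. There are integers $N',K'$, depending only on $n,N,K$, and the following data:
\begin{itemize}
\item finitely many $N'$-standard polytopes of positive dimension, called \emph{blocks}, whose relative interiors are pairwise disjoint and have union $U$;
\item a finite set $A\subseteq U\cap\frac1{N'}\Z^n$ with weights $\omega:A\to\R$.
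\end{itemize}
These data satisfy:
\begin{itemize}
\item[(B1)] Every face of a block is a block or is disjoint from $U$.
\item[(B2)] $|\cM|\setminus U$ is a finite union of $N'$-standard polytopes $Y$ such that $W\not\subseteq L(Y)$.
\item[(B3)] For each block $X$, give weight $0$ to the vertices of $X$ and weight $\omega$ to $A\cap X$. Then all cells of the resulting regular subdivision are $K'$-thin.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: Making the projection along $W$ simplicial.} This is a standard construction, compare \cite{ALT18}, and we only have to keep track of denominators. Let $r:=n-\dim(W)$. Choose $r$ integral forms of width at most $K$ on $|\cM|$ with common kernel $W$. After adding integers to them, they define an affine map $\pi:|\cM|\to[0,K+1]^r$.

Fix a rational triangulation $\cD$ of this cube such that every polytope in the cube whose vertices have denominators at most $N$ is a union of simplices of $\cD$. It depends only on $r,K,N$. The polytopes $\sigma\cap\pi^{-1}(\delta)$ with $\sigma\in\cM$ and $\delta\in\cD$ form a polyhedral subdivision of $\cM$.

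Let $p$ be a vertex of this subdivision, with $p\in\relint(\sigma)$ and $\pi(p)\in\relint(\delta)$. Then $\sigma\cap\pi^{-1}(\delta)=\{p\}$. Since $\pi(\sigma)$ is a union of simplices of $\cD$, it contains $\delta$. So $\delta$ is a vertex. The barycentric coordinates of $p$ are the unique solution of one of boundedly many linear systems, and hence have bounded denominators.

Triangulate this subdivision without new vertices, and call the result $\cM'$. Then $\pi$ maps each simplex of $\cM'$ onto a simplex of $\cD$, and vertices to vertices.

Call $\kappa\in\cM'$ a \emph{core} if $W\subseteq L(\kappa)$ and $\kappa$ is the carrier of $W$. A simplex $\sigma\in\cM'$ contains exactly one core if $W\subseteq L(\sigma)$, and none otherwise. Now $\sigma$ is the join of its fibers over the vertices of $\pi(\sigma)$, and $L(\sigma)\cap W$ is the direct sum of their direction spaces. So a simplex containing a core $\kappa$ has the form $\kappa*\lambda$ with
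\[\kappa=F_0*\dots*F_k,\qquad\dim(F_i)\ge1,\qquad W=\bigoplus_iL(F_i).\]
Here the $F_i$ and the vertices of $\lambda$ have affinely independent images under $\pi$. Identifying $\pi(\kappa)$ with $\Delta$, the fiber of $\kappa$ over $y$ is $\sum_iy_iF_i$.

\smallskip
\emph{Step 2: The blocks.} Let $y^*\in\relint(\Delta)$ be proportional to the vector $(1,1,\frac12,\dots,2^{1-k})$, with $y^*=(1)$ if $k=0$. At this point $m_{i-1}=y_i$ for all $i\ge1$. By induction on $i$, each $m_i$ is therefore affine on every segment from $y^*$ to $\partial\Delta$. For each $k$ fix a rational triangulation of $\partial\Delta$ on whose simplices all $m_i$ are affine. For a simplex $\beta$ of it, including $\beta=\emptyset$, all $m_i$ are then affine on $y^**\beta$.

Let $\kappa$ be a core and $R(\cdot)$ a member of the list in Lemma \ref{tiles}. Since the coefficients $t_j$ are affine and non-negative on $y^**\beta$,
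\[T_\beta:=\bigcup_{y\in y^**\beta}R(y)=\conv\bigl(R(z):z\text{ a vertex of }y^**\beta\bigr).\]
The blocks are the polytopes $T_\beta*\lambda$, for all choices of $\kappa$, $R(\cdot)$, $\beta$, and $\lambda$ in the link of $\kappa$ in $\cM'$. Their vertices have barycentric coordinates with bounded denominators. Choose a bounded $N'$ such that all blocks and all simplices of $\cM'$ are $N'$-standard and have vertices in $\frac1{N'}\Z^n$.

The relative interior of $T_\beta$ is the union of the sets $\relint R(y)$ with $y\in\relint(y^**\beta)$. It lies in $\relint(\kappa)$. By Lemma \ref{tiles}(4), these relative interiors are pairwise disjoint, and the $T_\beta$ cover a dense subset of $\kappa$, hence all of $\kappa$. No simplex contains two cores. So the blocks have disjoint relative interiors, they cover all simplices containing a core, and $U$ misses the other simplices.

A non-empty face $Y$ of $T_\beta$ has the form $\conv(R(z)^\xi:z\in I)$, where $\xi$ is a linear form on $W$ and $I$ is a set of vertices of $y^**\beta$. There are three cases.
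\begin{itemize}
\item If $\xi=0$ and $y^*\in I$, then $Y=T_{\beta'}$ for a face $\beta'$ of $\beta$.
\item If $y^*\notin I$, then $Y$ lies over $\partial\Delta$ and so misses $U$. On $\partial\Delta$ we have $t_0=m_k=0$. Hence $L(Y)\cap W\subseteq\bigoplus_{j\ge1}L(G_j)\ne W$.
\item If $\xi\ne0$, then over $y\in\relint(\Delta)$ the face $Y$ lies in the relative boundary of $R(y)$. It therefore misses the relative interiors of all tiles, and so misses $U$. Also $L(Y)\cap W\subseteq\ker(\xi)$.
\end{itemize}
Joining with a face of $\lambda$ changes neither $L(Y)\cap W$ nor the property of missing $U$. The faces of $\lambda$ themselves contain no core. This proves (B1) and (B2).

\smallskip
\emph{Step 3: The weights.} For each $\kappa$ and $R(\cdot)$ write
\[R:=R(y^*)=R_0+R_1,\qquad R_0:=t_0(y^*)G_0,\qquad R_1:=\sum_{j\ge1}t_j(y^*)G_j.\]
Apply Lemma \ref{cap} in $\aff(R)$ with the lattice $\aff(R)\cap\frac1{N'}\Z^n$. Put the points of this lattice in $\relint(R)$ into $A$, with the weights given by the lemma. For a block $X=T_\beta*\lambda$ built from $R(\cdot)$, the set $A\cap X$ consists of exactly these points, by (B1) and the description of the faces.

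Consider a cell of the regular subdivision of $X$, given by an affine function $a$. Let $\xi$ be the restriction of the linear part of $a$ to $W$. The cell lies in the convex hull of the following sets:
\begin{itemize}
\item the maximizers of $\xi-\omega$ in $R$;
\item the faces $R(z)^\xi$, for the vertices $z$ of $\beta$;
\item the vertices of $\lambda$.
\end{itemize}
In the first item it does not matter that we omitted the boundary lattice points of $R$ other than vertices, because $\omega$ vanishes on the boundary.

Lemma \ref{cap} gives a non-zero form on $W$, integral on $W\cap\Z^n$, of bounded width on the first set and on $R_1^\xi=\sum_{j\ge1}t_j(y^*)G_j^\xi$. Since $t_0(z)=0$, we have $R(z)^\xi=\sum_{j\ge1}t_j(z)G_j^\xi$. Width is additive under Minkowski sums, and the ratios $t_j(z)/t_j(y^*)$ are bounded. So the form has bounded width on each $R(z)^\xi$. Now (T3) yields (B3).
\end{proof}

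\section{Lattice simplices with fixed boundary}

The blocks of Proposition \ref{blocks} cut through the faces of $\cM$. In this section we avoid that.

\begin{prop}\label{exact}
Let $\kappa\subseteq\R^n$ be an $n$-dimensional lattice simplex. Let $W\ne0$ be $K$-defined over $\kappa$, with carrier $\kappa$. Then $\kappa$ has a triangulation without new vertices on $\partial\kappa$, with denominators at most $N'$, all of whose simplices are $K'$-thin. Here $N'$ and $K'$ depend only on $n$ and $K$.
\end{prop}

We fix $\kappa$ and $W$ for the rest of the section. A triangulation of $\kappa$ is \emph{admissible} if it has an interior vertex and no new vertices on $\partial\kappa$. The \emph{type} of one of its simplices is the face of $\kappa$ spanned by the vertices of $\kappa$ that it contains. This is a proper face, possibly empty. We will treat the types one at a time.

Since blocks need not meet face to face, we use two auxiliary constructions. A \emph{cell partition} of $\kappa$ is a finite family of rational polytopes, called cells, whose relative interiors partition $\kappa$, such that each cell is a union of relative interiors of cells. Suppose that the proper faces of $\kappa$ are cells. Keep these faces. Triangulate the other cells in order of increasing dimension, by coning over the already triangulated boundary from the average of a maximal affinely independent set of vertices. The result is the \emph{derived triangulation}. It has no new vertices on $\partial\kappa$, and its denominators are bounded if those of the cells are.

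Next, given a complex $\cM$ and an integer $B\ge1$, cut each simplex by all hyperplanes $\sum_va_vx_v=0$, where the $x_v$ are barycentric coordinates and the $a_v$ are integers with $|a_v|\le B$. This is compatible with passing to faces, so it gives a polyhedral subdivision $\cA$ of $\cM$. A simplex contains only boundedly many $N'$-standard polytopes. Hence, for a suitable bounded $B$, each of them is a union of cells of $\cA$. The vertices of $\cA$ have barycentric coordinates with bounded denominators.

\begin{lemma}\label{type}
Let $\cK$ be an admissible triangulation with denominators at most $N$, and let $\Phi$ be a proper face of $\kappa$, possibly empty. Then $\cK$ has an admissible refinement $\cK'$ with denominators at most $N''$ such that each simplex of $\cK'$ of type $\Phi$ is $K''$-thin or lies in a simplex of $\cK$ of strictly larger type. Here $N''$ and $K''$ depend only on $n,K,N$.
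\end{lemma}

\begin{proof}
Let $\cL$ be the complex of all $\tau\in\cK$ of empty type with $\Phi*\tau\in\cK$.

\smallskip
\emph{The case $\Phi=\emptyset$.} Apply Proposition \ref{blocks} to $\cM=\cL$, and choose $\cA$ as above. Consider the following polytopes:
\begin{itemize}
\item the simplices of $\cK$ not in $\cL$;
\item the cells of $\cA$ disjoint from $U$;
\item the cells of the regular subdivisions of the blocks whose relative interiors lie in $U$.
\end{itemize}
The subdivision of a block restricts to the chosen one on each face that is a block. By (B1), any other face contains no point of $A$. Such a face is not subdivided, and it is a union of cells of $\cA$ disjoint from $U$. So these polytopes form a cell partition. The cells of the last two kinds are thin, with a bounded constant, by (B2), (T1) and (B3). The derived triangulation has the required property.

\smallskip
\emph{The case $\Phi\ne\emptyset$.} Let $\rho:\R^n\to\R^n/L(\Phi)$ be the projection. We use the lattice $\rho(\Z^n)$ in the quotient, and put $o:=\rho(\Phi)$. Since $\kappa$ is the carrier of $W$, the subspace $\overline W:=\rho(W)$ is non-zero.

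Choose independent integral forms $\ell_i$ of width at most $K$ on $\kappa$ with common kernel $W$. A combination $\sum a_i\ell_i$ vanishes on $L(\Phi)$ if and only if it vanishes on the edge vectors of $\Phi$. This is a system of equations in the $a_i$ with bounded integer coefficients, so its solution space is spanned by bounded integer vectors. Hence $\overline W$ is $K_1$-defined over $\rho(\kappa)$ for a bounded $K_1$.

Near a point of $\relint(\Phi)$, the simplex $\Phi*\tau$ is the product of $L(\Phi)$ and the cone at $o$ over $\rho(\tau)$. So the simplices $o*\rho(\tau)$ with $\tau\in\cL$, together with their faces, form a complex. Let $\cM$ be its image under the homothety with center $o$ and ratio $\frac12$. Apply Proposition \ref{blocks} to $\cM$ and $\overline W$, and choose $\cA$ as above. Note that $o\notin U$, as blocks have positive dimension.

\smallskip
We now lift these data. The points of $|\cM|$ have the form $to+(1-t)\rho(x)$ with $x\in|\cL|$ and $\frac12\le t\le1$. For a polytope $Y$ in a simplex of $\cM$ and a non-empty face $\Psi$ of $\Phi$, put
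\[Y_\Psi:=\rho^{-1}(Y)\cap|\Psi*\cL|.\]
This is a polytope whose fibers over $Y$ are translates of $t\Psi$. Since $t>0$, its faces are the $Y'_{\Psi'}$ for non-empty faces $Y'$ of $Y$ and $\Psi'$ of $\Psi$. If the vertices of $Y$ have barycentric coordinates with bounded denominators, then the vertices of $Y_\Psi$ have bounded denominators.

For each $y\in A$ we choose a point $\tilde y\in\relint(\{y\}_\Phi)$ with bounded denominator. To see that this is possible, let $e_0,\dots,e_j$ be the vertices of $\Phi$, where $j<n$. The fiber is
\[\Bigl\{b+\sum_{i=1}^jx_i(e_i-e_0):x_i\ge0,\ \sum_ix_i\le t\Bigr\}\]
for some $b$, and its affine hull $\rho^{-1}(y)$ contains a point of $\frac1{N'}\Z^n$. Add integer multiples of the vectors $\frac1{2n}(e_i-e_0)$ to this point until $0<x_i\le\frac1{2n}$ for all $i$. Then $\sum_ix_i<\frac12\le t$, as needed.

For each block $X$, subdivide $X_\Phi$ regularly, with weight $0$ at its vertices and weight $\omega(y)$ at $\tilde y$ for $y\in A\cap X$. Let $\widetilde U$ be the union of the sets $\relint(X_\Phi)$.

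\smallskip
Next we build a cell partition of $\kappa$. Start with $\cK$. Cut each simplex $\Psi*\tau$, with $\Psi\subseteq\Phi$ and $\tau\in\cL$ both non-empty, along the hyperplane halfway between $\Psi$ and $\tau$. The polytopes $\sigma_\Psi$ with $\sigma\in\cM$ are now cells. Replace them by
\begin{itemize}
\item[(i)] the polytopes $C_\Psi$ with $C\in\cA$, where $\Psi\ne\Phi$ or $C\cap U=\emptyset$;
\item[(ii)] the cells of the regular subdivisions of the $X_\Phi$ whose relative interiors lie in $\widetilde U$.
\end{itemize}
The relative interiors of the cells (ii) partition $\widetilde U$, and those of the cells (i) partition the rest of the replaced region. Faces of cells (i) are again of kind (i). A face of $X_\Phi$ is either $Y_\Phi$ for a block $Y$, or it contains no point $\tilde y$ and is a union of cells (i). So we again have a cell partition. The faces $\Psi=\{o\}_\Psi$ are of kind (i), and the other proper faces of $\kappa$ have not been touched. Let $\cK'$ be the derived triangulation. It is admissible, refines $\cK$, and has bounded denominators.

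\smallskip
Let $S\in\cK'$ be of type $\Phi$, and let $Z$ be the cell whose relative interior contains that of $S$. Then $Z\supseteq S\supseteq\Phi$. If $Z$ is not a simplex of $\cK$ of larger type, then it is of kind (i) with $\Psi=\Phi$, or of kind (ii).

In the first case $\rho(Z)=C$ is thin with respect to $\overline W$, by (B2) and (T1). In the second case $Z$ is a cell of some $X_\Phi$, given by an affine function $a$. The vertices of $\Phi$ are vertices of $Z$ and have weight $0$. So $a$ vanishes on $\Phi$ and factors through $\rho$. Since $\rho$ maps the weighted configuration of $X_\Phi$ onto that of $X$, the image $\rho(Z)$ is a cell of the regular subdivision of $X$. It is thin with respect to $\overline W$ by (B3).

In both cases, composing the corresponding linear form with $\rho$ shows that $Z$, and hence $S$, is thin with respect to $W$, with a bounded constant.
\end{proof}

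\begin{proof}[Proof of Proposition \ref{exact}]
Start with the stellar subdivision of $\kappa$ at its barycenter. Apply Lemma \ref{type} to all proper faces $\Phi$ in order of decreasing dimension, ending with $\Phi=\emptyset$. After each step, all simplices whose type has been treated are thin. Indeed, a simplex of a refinement lies in an old simplex of the same or a larger type, and thinness passes to subpolytopes. There are $2^{n+1}-1$ steps, so the constants remain bounded.
\end{proof}

\section{Proof of Theorem \ref{ext}}

For a rational simplex $\sigma\subseteq\R^n$ let $W_K(\sigma)$ be the common kernel of all integral linear forms of width at most $K$ on $\sigma$. This subspace lies in $L(\sigma)$. It grows with $\sigma$ and shrinks as $K$ grows.

If $\sigma$ is smooth and $K\ge1$, then $W_K(\sigma)=0$. To see this, extend the vectors $\hat p$ to a basis of $\Z^{n+1}$. The dual basis consists of integral affine functions with values in $[0,1]$ on $\sigma$, and their linear parts span the dual of $\R^n$.

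\begin{lemma}\label{round}
Let $W:=W_K(\sigma)\ne0$, and let $\tau\subseteq\sigma$ be a rational simplex which is $K'$-thin with respect to $W$. Then $W_{K'+nK}(\tau)\subsetneq W$.
\end{lemma}

\begin{proof}
Let $\ell$ be a real form showing that $\tau$ is $K'$-thin. Choose an integral form $\ell'$ with the same restriction to $W$. Then $\ell'-\ell=\sum_ia_i\ell_i$ with real $a_i$ and at most $n$ integral forms $\ell_i$ of width at most $K$ on $\sigma$. The integral form
\[\ell'-\sum_i\lfloor a_i\rfloor\ell_i=\ell+\sum_i(a_i-\lfloor a_i\rfloor)\ell_i\]
has width at most $K'+nK$ on $\tau$ and does not vanish on $W$.
\end{proof}

\begin{lemma}\label{drop}
Let $q,K\ge1$. Let $\cK$ be a complex in $\R^n$ with denominators at most $N$ and $\dim W_K(\sigma)\le q$ for all $\sigma\in\cK$. Then $\cK$ has a refinement $\cK'$ which contains its smooth simplices, has denominators at most $N'$, and satisfies $\dim W_{K'}(\tau)\le q-1$ for all $\tau\in\cK'$. Here $N'$ and $K'\ge K$ depend only on $n,N,K$.
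\end{lemma}

\begin{proof}
Call $\kappa\in\cK$ \emph{critical} if $W_K(\kappa)$ has dimension $q$ and carrier $\kappa$. If $\sigma$ contains a critical face $\kappa$, then $W_K(\sigma)=W_K(\kappa)$ by dimension, so $\kappa$ is the carrier of $W_K(\sigma)$. Hence a simplex has at most one critical face, and a smooth simplex has none.

For each critical $\kappa$, apply Proposition \ref{exact} to the lattice simplex $N!\,\kappa$ in its affine hull, with $W=W_K(\kappa)$, and scale back. We obtain a triangulation of $\kappa$ into thin simplices $\tau$, with bounded constants and denominators, and without new vertices on $\partial\kappa$. Replace each simplex $\kappa*\lambda$ of $\cK$ by the joins $\tau*\lambda$. This gives a refinement $\cK'$ in which all simplices without a critical face are unchanged.

By (T2), the simplices $\tau*\lambda$ are thin with respect to $W_K(\kappa*\lambda)$. So Lemma \ref{round} applies to them.

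It remains to consider $\sigma\in\cK$ without a critical face such that $W:=W_K(\sigma)$ has dimension $q$. Let $\kappa$ be the carrier of $W$ in $\sigma$. Since $\kappa$ is not critical, $W_K(\kappa)\subsetneq W$. Thus $\kappa$ is $K$-thin with respect to $W$. By (T2) so is $\sigma$, and Lemma \ref{round} applies again.
\end{proof}

To finish we use the usual resolution of toric singularities: every rational fan has a smooth refinement containing all of its smooth cones \cite[Theorem 11.1.9]{CLS11}.

\begin{proof}[Proof of Theorem \ref{ext}]
Apply Lemma \ref{drop} for $q=n,n-1,\dots,1$, starting with $K=1$. We may then assume that $W_K(\sigma)=0$ for all $\sigma\in\cK$, with $K$ and the denominators bounded.

Let $\sigma\in\cK$ have dimension $j$. Choose $j$ integral forms of width at most $K$ on $\sigma$ which are independent on $L(\sigma)$. Add integers to them so that their values on $\sigma$ lie in $[0,K+1]$. Together with the constant function $1$ they embed $\Lambda_\sigma$ into $\Z^{j+1}$. This embedding preserves the last coordinate and maps the vectors $\hat p$ into a bounded box. These vectors span a sublattice of bounded index, so there are only boundedly many possibilities for the image of $\Lambda_\sigma$. Hence the lattice $\Lambda_\sigma$, with its last coordinate and the vectors $\hat p$, belongs to a finite list of isomorphism types depending only on $n$ and $N$.

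We refine the skeleta of $\cK$ one after another. Suppose that the $(j-1)$-skeleton has a smooth refinement with bounded denominators which contains its smooth simplices. Let $\sigma$ be a $j$-simplex. If $\sigma$ is smooth, its boundary has not been subdivided, and we keep $\sigma$. Otherwise we cone the triangulated boundary from the barycenter and resolve the associated fan, keeping its smooth cones. This extends the given triangulation of $\partial\sigma$ to a smooth triangulation of $\sigma$.

Choose such an extension with the smallest possible largest denominator. The pair consisting of $\sigma$ and its boundary triangulation belongs to a finite list of isomorphism types depending only on $n$ and $N$. So the new denominators are bounded.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{res}}

\begin{proof}[Proof of Theorem \ref{res}]
For $\sigma\in\cK$ let $\sigma^{\rm s}$ be the face spanned by $\supp(\sigma)$, and let $\sigma^{\rm a}$ be the face spanned by the remaining vertices. Then
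\begin{equation}\label{split}
\Lambda_\sigma=\Lambda_{\sigma^{\rm s}}\oplus\bigoplus_{v\text{ a vertex of }\sigma^{\rm a}}\Z\hat v.
\end{equation}
By induction on $\dim(\sigma)$ we construct smooth triangulations $\cT(\sigma)$, compatible with passing to faces, such that
\begin{equation}\label{join}
\cT(\sigma)=\cT(\sigma^{\rm s})*\sigma^{\rm a}.
\end{equation}

If $\sigma^{\rm s}\ne\sigma$, take \eqref{join} as the definition. This triangulation is smooth by \eqref{split}. To check compatibility, write a proper face of $\sigma$ as $\tau=\tau_0*\tau_1$ with $\tau_0\subseteq\sigma^{\rm s}$ and $\tau_1\subseteq\sigma^{\rm a}$. By \eqref{split} we have $\tau^{\rm s}=\tau_0^{\rm s}$. So the restriction of $\cT(\sigma)$ to $\tau$ is
\[\cT(\tau_0)*\tau_1=\cT(\tau^{\rm s})*\tau_0^{\rm a}*\tau_1=\cT(\tau).\]

If $\sigma^{\rm s}=\sigma$, then $\dim(\sigma)\le s-1$. The boundary of $\sigma$ already has a smooth triangulation. Cone it from the barycenter and apply Theorem \ref{ext} in the lattice of $\aff(\sigma)$. The boundary triangulation is preserved, and we let $\cT(\sigma)$ be the result.

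New vertices arise only in this second case, and only in dimensions below $s$. By induction on the dimension, their denominators are bounded by a function $H(s)$. Properties (2) and (3) follow from \eqref{join}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toric}]
We have $\deg(P)\le d$. Let $\cK$ be a lattice triangulation of $P$. By monotonicity and Theorem \ref{nill}, Theorem \ref{res} applies with $s=4d-1$. The cones over the simplices of $\cT$ define a toric resolution of $X_P$. A face of $P$ which is a unimodular simplex belongs to $\cK$, hence to $\cT$. So the resolution is an isomorphism over the smooth locus. The divisor of a vertex $p$ has log discrepancy $\den(p)$.
\end{proof}

To pass from smooth to unimodular triangulations we need the well-known chimney lemma, see \cite{HPPS21}.

\begin{lemma}\label{chimney}
Let $Q$ be a lattice polytope with a unimodular triangulation, and let $z$ be an integral affine function which is non-negative and not identically zero on $Q$. Then $\{(y,t):y\in Q,\ 0\le t\le z(y)\}$ has a unimodular triangulation.
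\end{lemma}

\begin{proof}
The preimages of the simplices form a lattice subdivision. Refine it to a triangulation using all lattice points. A full-dimensional simplex has $\dim(Q)+2$ vertices, and they lie over the $\dim(Q)+1$ vertices of a unimodular simplex. So it consists of one vertical edge of length one and a single vertex over each remaining vertex of the base. Such a simplex is unimodular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $s:=4d-1$ and $H:=H(s)$. We first construct the factor $c$ and a family of model simplices, independently of $P$.

Let $I:=\{1,\dots,s\}\times\{1,\dots,sH\}$. For positive integers $m$ and $c$ put
\[Q_m(c):=\Bigl\{(x,z)\in\R_{\ge0}^I\times\R_{\ge0}^m:\sum_{(j,h)\in I}h\,x_{j,h}+z_1+\dots+z_m=c\Bigr\},\]
with the lattice of integer points in its affine hull. The simplex $Q_1((sH)!)$ is a lattice simplex. By Theorem \ref{kmw} there is a multiple $c$ of $(sH)!$, depending only on $d$, such that $Q_1(c)$ has a unimodular triangulation. Splitting the last coordinate into two summands identifies $Q_{m+1}(c)$ with
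\[\{(y,t):y\in Q_m(c),\ 0\le t\le z_m(y)\}.\]
By Lemma \ref{chimney}, $Q_m(c)$ therefore has a unimodular triangulation for every $m$, with the same $c$.

Now let $\deg(P)\le d$, and let $\cK$ be any lattice triangulation of $P$. By monotonicity and Theorem \ref{nill}, its simplices have supports of size at most $s$. Let $\cT$ be the refinement given by Theorem \ref{res}. Call a vertex \emph{light} if it is a lattice point, and \emph{heavy} otherwise. Each simplex of $\cT$ is the join of a light face and a heavy face, and the latter has at most $s$ vertices.

Subdivide all heavy faces barycentrically, representing a non-empty heavy face $\eta$ by the vector $\sum_{p\in\eta}\hat p$, where the sum runs over its vertices. Extend this subdivision by joins with the light faces. The resulting triangulation $\cT'$ is again smooth. Label the vertex belonging to $\eta$ by
\[\Bigl(\dim(\eta)+1,\ \sum_{p\in\eta}\den(p)\Bigr)\in I.\]
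The second entry is the denominator of this vertex. The heavy vertices of a simplex of $\cT'$ come from a chain of faces, so their labels are distinct. Label the light vertices of $\cT'$ by the distinct numbers $1,\dots,m$.

Let $\tau\in\cT'$. Since $\tau$ is smooth, the map $(x_p)\mapsto\sum_px_p\den(p)\,p$ is a lattice isomorphism from
\[\Bigl\{(x_p)\ge0:\sum_p\den(p)\,x_p=c\Bigr\}\]
onto $c\tau$. The labels thus identify $c\tau$ with a face of $Q_m(c)$, together with its lattice. These identifications agree on common faces of simplices. Pulling back one unimodular triangulation of $Q_m(c)$ gives a unimodular triangulation of $cP$ which refines $c\cK$. So we can take $c(d):=c$.
\end{proof}

\end{document}
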